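\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cZ}{\mathcal Z}

\title{Deterministic Local Important Separators\\ and Lean Decompositions in $k^{O(k)}n+O(m)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic local algorithm for important separators. Given vertices $s,t$ of an undirected graph, it lists all important $s$-$t$ separators of size at most $k$ and volume at most $\nu$ in time $4^kk^{O(1)}\nu$. The recent algorithm of Anand, Lee, Long and Saranurak is randomized and has an extra $\log n$ factor.

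We then show that a $k$-lean tree decomposition of an $n$-vertex $m$-edge graph can be computed deterministically in time $k^{O(k)}n+O(m)$. Anand et al.\ posed this running time as a goal. It improves the $k^{O(k^2)}n+O(m)$ bound of Korhonen (STOC 2025). A lean decomposition is unbreakable with optimal parameters, so we also improve the randomized $k^{O(k)}m\,\mathrm{polylog}(n)$-time construction of a $(5k,k)$-unbreakable decomposition by Anand et al. The same time bound follows for $k$-edge-connected components, $k$-Gomory--Hu trees and $k$-vertex connectivity.
\end{abstract}

\section{Introduction.}

Many parameterized algorithms for cut problems rest on two tools. \emph{Important separators}~\cite{Mar06,CLL09} reduce the search for a separator of size $k$ to $4^k$ extremal candidates. \emph{Unbreakable decompositions}~\cite{CLPPS19} split a graph along small separators into parts that no small separator divides further. Both tools are used inside larger algorithms, so their dependence on $k$ and on the size of the graph both matter.

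Anand, Lee, Long and Saranurak~\cite{ALLS26} recently connected the two. They showed how to enumerate important separators \emph{locally}, in time nearly proportional to the volume of the source side, and used this to construct unbreakable decompositions faster. We improve both results.

\paragraph{Local Important Separators.}
The volume of an $s$-$t$ separator is the total degree of the vertices that it leaves connected to $s$. The main theorem of~\cite{ALLS26} lists the important separators of size at most $k$ and volume at most $\nu$ in time $4^k\poly(k)\,\nu\log n$, with high probability. The randomness comes from the local cut algorithm of Forster et al.~\cite{FNSYY20}. The known deterministic substitutes take time $k^{O(k)}\nu$~\cite{CHILP17} or $\tilde O(k\nu^{3/2})$~\cite{NSY19}, even to find one cut. We show that in undirected graphs neither loss is needed.

\begin{theorem}[Local Important Separators]\label{thm:local}
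Given an undirected graph $G$, vertices $s,t$ and integers $k,\nu\ge1$, a deterministic algorithm outputs at most $4^k$ $s$-$t$ separators of size at most $k$ and volume at most $\nu$, among them all the important ones. It runs in time $4^kk^{O(1)}\nu$.
\end{theorem}

The algorithm prints the source side of each separator, and for such output the bound is optimal up to $\poly(k)$. Indeed, a deep binary tree rooted at $s$, with its leaves adjacent to $t$, has $4^k/\poly(k)$ important separators of size $k$, and a long path hanging from $s$ belongs to all their source sides. Along the way we obtain a deterministic $k^{O(1)}\nu$-time algorithm for local vertex cuts (Corollary~\ref{cor:localcut}).

\paragraph{Lean and Unbreakable Decomposition.}
A set is $(q,k)$-unbreakable if every separation of order at most $k$ has at most $q$ of its vertices on one of the sides. A tree decomposition is $k$-lean if its adhesions have size less than $k$ and any two sets of $p\le k$ vertices, each inside a bag, are joined by $p$ disjoint paths unless a smaller adhesion lies between the two bags. Such decompositions always exist~\cite{Tho90,BD02,CDHH14}. A $(k+1)$-lean decomposition has adhesion at most $k$, and its bags are $(i,i)$-unbreakable for all $i\le k$. These parameters are the best possible~\cite{CKLPPSW21}.

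Table~\ref{tab} lists the known constructions. Those with a $k^{O(k)}$ dependence are not linear in the graph size and do not give leanness. The one linear-time algorithm, due to Korhonen~\cite{Kor25}, gives leanness but pays $k^{O(k^2)}$. The authors of~\cite{ALLS26} name a $k$-lean decomposition in time $k^{O(k)}m$, or even $2^{O(k)}m$, as the goal of this line of work. We prove the first of these bounds.

\begin{table}[h]
\centering\small
\begin{tabular}{lllll}
\hline
Reference & Guarantee & Adhesion & Time & Deterministic\\
\hline
\cite{CKLPPSW21} & $(i,i)$-unbreakable, all $i\le k$ & $k$ & $k^{O(k)}n^{O(1)}$ & yes\\
\cite{ALLLS25} & $(O(k/\epsilon),k)$-unbreakable & $O(k/\epsilon)$ & $(k/\epsilon)^{O(k/\epsilon)}m^{1+\epsilon}$ & no\\
\cite{Kor25} & $(k+1)$-lean & $k$ & $k^{O(k^2)}n+O(m)$ & yes\\
\cite{ALLS26} & $(5k,k)$-unbreakable & $4k$ & $k^{O(k)}m\,\mathrm{polylog}(n)$ & no\\
Theorem~\ref{thm:lean} & $(k+1)$-lean & $k$ & $k^{O(k)}n+O(m)$ & yes\\
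\hline
\end{tabular}
\caption{Decompositions whose bags are unbreakable by vertex separators.}\label{tab}
\end{table}

\begin{theorem}[Lean Decomposition]\label{thm:lean}
Given a graph with $n$ vertices and $m$ edges and an integer $k\ge1$, a deterministic algorithm computes a $k$-lean tree decomposition in time $k^{O(k)}n+O(m)$.
\end{theorem}

Korhonen~\cite{Kor25} reduces each of the following problems, in time $k^{O(1)}n+O(m)$, to computing a $k$-lean decomposition of a graph of size $k^{O(1)}n$. His $k^{O(k^2)}$ bounds for them therefore improve too.

\begin{corollary}
In deterministic time $k^{O(k)}n+O(m)$ one can compute the $k$-edge-connected components of a graph, compute a $k$-Gomory--Hu tree, and find a vertex cut of size less than $k$ if there is one.
\end{corollary}

\paragraph{What Remains Open.}
We do not reach $2^{O(k)}m$. Even $2^{O(k)}n^{O(1)}$ is open for the guarantee of~\cite{CKLPPSW21}, although Kumabe~\cite{Kum26} and Anand, Kipouridis and W\k{e}grzycki~\cite{AKW26} recently achieved it for the weaker notion of $(O(k),k)$-\emph{edge}-unbreakability. For us the main obstacle is the enumeration in Lemma~\ref{lem:cand}. The decompositions of~\cite{ALLLS25,ALLS26} also have small depth and are unbreakable within their subtrees. Theorem~\ref{thm:lean} does not claim these two properties.

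\section{Technical Overview.}

\paragraph{Local Important Separators.}
The local cut algorithms of~\cite{CHILP17,FNSYY20} repeatedly push a unit of flow from $s$ to a vertex that should lie outside the unknown source side $A$. One wrong choice is fatal, so they branch or use randomness. We give every vertex capacity $k+1$, which makes $k$ wrong choices harmless. We then reserve, around each chosen endpoint, a private connected set that is too large to fit in $A$. If the endpoint lies in $A$, its set contains a vertex of the separator. Hence at most $k$ choices are ever wrong.

\paragraph{Lean Decomposition.}
As in~\cite{Kor25}, we cut the graph along \emph{doubly well-linked} separations into $(Q,k-1)$-unbreakable parts, compute a lean decomposition of each part, and glue the results. Here $Q=k^{O(k)}$.

An exhaustive local search inside a part costs $Q^{O(k)}$, which we cannot afford. Instead we guess at most $k$ vertices of the bag, with $\poly(k)$ choices for each, and finish with one local cut computation. This builds on the witness elimination of~\cite{ALLS26} and costs $k^{O(k)}Q^{O(1)}$ per vertex.

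Our construction of the parts differs from that of~\cite{Kor25} and rests on two observations. First, if all separations of order less than $j$ are unbalanced, then every sufficiently balanced separation of order $j$ is doubly well-linked. So the parts can be read off from $k$ rounds of lean decompositions, with parameters $1,2,\dots,k$.

This looks circular, and the second observation breaks the circle. Given a coarse unbreakable decomposition, we find a set $W$, containing a tiny fraction of the vertices, such that every small separator can be moved into $W$ while few vertices change sides. The $k$ rounds can then run recursively on $W$ alone. The coarse decomposition comes from one more recursive call, on $(1-\epsilon)n$ vertices, by the technique of Bodlaender~\cite{Bod96} and Korhonen~\cite{Kor25}. All the calls together involve at most $(1-\epsilon/2)n$ vertices, so the total time is linear.

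\paragraph{Organization.}
Section~\ref{sec:local} proves Theorem~\ref{thm:local}. Section~\ref{sec:unb} computes lean decompositions of unbreakable graphs, and Section~\ref{sec:confine} constructs $W$. Section~\ref{sec:main} proves Theorem~\ref{thm:lean}.

\section{Preliminaries.}

Graphs are simple and undirected, and need not be connected. We use the word RAM and adjacency lists with stored degrees. For a vertex set $A$, let $N(A)$ be the set of vertices outside $A$ with a neighbor in $A$, let $N[A]=A\cup N(A)$, and let $\vol(A)$ be the sum of the degrees in $A$. The function $|N(\cdot)|$ is submodular.

\paragraph{Separations.}
A \emph{separation} is a pair $(L,R)$ with $L\cup R=V(G)$ and no edge between $L\setminus R$ and $R\setminus L$. Either difference may be empty. Its \emph{separator} is $L\cap R$ and its \emph{order} is $|L\cap R|$. A set $U$ is \emph{$(q,k)$-unbreakable} if $\min(|L\cap U|,|R\cap U|)\le q$ for all separations of order at most $k$. A graph is $(q,k)$-unbreakable if its vertex set is.

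\paragraph{Tree Decompositions.}
Let $(T,\beta)$ be a tree decomposition. The \emph{adhesion} of an edge $tt'$ is $\beta(t)\cap\beta(t')$. The unions of the bags on the two sides of the edge form a separation with this separator. The \emph{torso} of $t$ is $G[\beta(t)]$ with every incident adhesion made into a clique. We use three standard facts.
\begin{itemize}
\item Each component of $G-\beta(t)$ has its neighborhood inside one adhesion at $t$.
\item A set whose vertices pairwise share a bag lies in one bag.
\item Every separation of a torso extends to a separation of $G$ with the same separator.
\end{itemize}

\begin{definition}[Witnesses and Leanness]
A \emph{witness} for nodes $t_1,t_2$, possibly equal, is a separation $(L,R)$ of order $\ell<k$ such that $L\cap\beta(t_1)$, $R\cap\beta(t_2)$ and all adhesions on the $t_1$--$t_2$ path have more than $\ell$ vertices. A tree decomposition is \emph{$k$-lean} if all its adhesions have size less than $k$ and it has no witness.
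\end{definition}

By Menger's theorem this agrees with the definition in the introduction.

Suppose that the adhesions have size $O(k)$ and that $T$ is rooted. With tree traversals and radix sort, the following operations take time $k^{O(1)}$ times the size of their input.
\begin{itemize}
\item Building all torsos, and locating given sets that are known to lie in a bag. For the latter, take the deepest among the topmost nodes of the vertices in the set.
\item \emph{Cleaning}: contract each node whose bag is contained in the bag of its parent. This leaves at most $n+1$ nodes and creates no witness.
\item \emph{Chaining}: whenever children $c_1,\dots,c_r$ of a node have the same adhesion to it, make each $c_{i+1}$ a child of $c_i$. This keeps all bags and adhesions. Afterwards no node has more than three incident edges with the same adhesion.
\end{itemize}

\begin{theorem}[Nagamochi and Ibaraki~\cite{NI92}]\label{thm:NI}
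In time $O(n+m)$ one can compute a spanning subgraph with at most $kn$ edges in which the ends of each omitted edge are joined by $k$ internally disjoint paths.
\end{theorem}

This subgraph has the same separations of order less than $k$ as $G$. Two graphs with that property have the same tree decompositions of adhesion less than $k$, and the same $k$-lean ones.

\section{Local Algorithm: Proof of Theorem~\ref{thm:local}.}\label{sec:local}

\subsection{Section Preliminaries.}

We represent an $s$-$t$ separator by its \emph{side}, a connected set $A\ni s$ that avoids $N[t]$. The separator is $N(A)$ and its volume is $\vol(A)$. It is \emph{important} if no side $A'\supsetneq A$ has $|N(A')|\le|N(A)|$. We may assume that $s\notin N[t]$ and that $1\le\deg(s)\le\nu$, since the other cases are trivial. Arrays indexed by vertices are initialized lazily.

Fix a set $F$ of deleted vertices. In this section $N(A)$ and all paths and trees are taken in $G-F$, while degrees and $N[t]$ are taken in $G$. Call a set $A$, connected or not, \emph{small} if it avoids $F\cup N[t]$, has volume at most $\nu$, and has $|N(A)|\le k$.

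We maintain a set of \emph{blocked} vertices, none of which lies in a small set. Initially these are the vertices of $N[t]$ and the vertices of degree more than $\nu$. We recognize them when we meet them. A blocked vertex has \emph{weight} $\nu+1$, and any other vertex has weight equal to its degree.

\subsection{Choosing Exits.}

A \emph{guard} is a tree of weight more than $\nu$ whose unblocked vertices have total weight at most $2\nu$. One of its vertices is designated as its \emph{exit}. Any tree of weight more than $\nu$ can be \emph{trimmed} to a guard with a prescribed exit and at most $\nu+1$ vertices: grow a subtree from the exit until its weight exceeds $\nu$.

A guard is not contained in any small set $A$, so if it meets $A$ then it meets $N(A)$. Hence \emph{a small set contains at most $k$ exits of any family of vertex-disjoint guards.}

\begin{lemma}\label{lem:exit}
Suppose we are given $r$ disjoint guards and a tree $K$ of unblocked vertices with weight at least $(r+1)(k+3)\nu$. In time $(r+1)^{O(1)}(|K|+\nu)$, possibly after blocking more vertices, we can find disjoint guards for the same $r$ exits and a vertex $z\in K$ that is either blocked or the exit of one more guard disjoint from them.
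\end{lemma}

\begin{proof}
Call the components of $K$ minus the guards \emph{twigs}. If a twig has weight more than $\nu$, we trim it to the new guard. Otherwise we attach each twig to a guard by an edge of $K$. The twigs weigh more than $r(k+1)\nu$ in total, so some guard $Y$ receives weight more than $(k+1)\nu$. Let $Y^+$ be the tree formed by $Y$ and its twigs. The \emph{load} of a subtree of $Y^+$ is the weight of its twig vertices.

Suppose that some edge splits $Y^+$ into two trees of load more than $\nu$. We trim one of them to a guard for the exit of $Y$, and the other to a guard for any of its twig vertices. This finishes the proof in this case.

Otherwise, direct each edge toward its side of larger load, and let $c$ be a sink. Every component of $Y^+-c$ has load at most $\nu$. If $c$ were in a small set $A$, then all but $k$ of these components would avoid $N(A)$ and so lie in $A$. This would give $\vol(A)>(k+1)\nu-k\nu=\nu$. Hence we may block $c$. If $c\in K$, we return $z=c$.

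If $c\notin K$, then $c\in Y$ and no twig is attached at $c$. The total load exceeds $2\nu$, so $c$ has at least three neighbors in $Y$, and $Y$ is not a path. We replace $Y$ by the path in $Y$ from its exit to $c$, trim it, and start over. Each restart turns one more guard into a path, so there are at most $r$ restarts.
\end{proof}

\subsection{Local Cuts.}

Let $C$ be a connected set of volume at most $\nu$ that avoids $F\cup N[t]$. A \emph{flow} of value $\phi$ from $C$ consists of a list of $\phi$ exits and a path from $C$ to each exit outside $C$, subject to the following conditions.
\begin{itemize}
\item Each entry of the list is blocked or has its own guard, and the guards are disjoint.
\item Each path meets $C$ only in its first vertex.
\item Each vertex outside $C$ lies on at most $k+1$ paths, counting ends.
\end{itemize}
A small set $A\supseteq C$ contains at most $k$ entries of the list, and the paths to the other entries meet $N(A)$. So $\phi\le(k+1)|N(A)|+k$, that is,
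\begin{equation}\label{eq:flow}
|N(A)|\ge\lfloor\phi/(k+1)\rfloor\qquad\text{for every small }A\supseteq C.
\end{equation}

We start from the empty flow and repeat the following step.

\begin{lemma}\label{lem:step}
Given a flow of value $\phi<(k+1)^2$ and the list $N(C)$, we can do one of the following.
\begin{enumerate}
\item Increase $\phi$ by one, in time $k^{O(1)}\nu$.
\item Get \emph{stuck}, and return a connected set $A\supseteq C$ that avoids $N[t]$, with $|N(A)|\le\lfloor\phi/(k+1)\rfloor$ and $\vol(A)=O(k^3\nu)$. This takes time $O(k^2+k\,\vol(A\setminus C))$. For each $x\in N(A)$, every path of the flow meets $A\cup\{x\}$ in an initial segment.
\end{enumerate}
\end{lemma}

\begin{proof}
Form the usual network. Contract $C$ to a source, split every other vertex $v$ into an arc $v^-v^+$ of capacity $k+1$, and give infinite capacity to the arcs that represent edges. A path to an exit $z$ ends at $z^+$.

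Call $v$ \emph{reachable} if $v\in C$ or the residual network has a path from the source to $v^+$. We can route one more unit to any reachable vertex, and then decompose the flow into paths again. By following reverse arcs we also see:
\begin{quote}
$(\dagger)$ If the residual network has a path from the source to $v^-$ or $v^+$, then all vertices that precede $v$ on a flow path are reachable.
\end{quote}

Search the residual network from the source. If the search reaches $v^+$ for a blocked $v$, we take $v$ as the new exit.

Suppose instead that the vertices reached outside $C$ attain weight $(k+1)^2(k+3)\nu$. We stop, and add to them $C$ and all vertices that precede them on flow paths. The resulting set is reachable by $(\dagger)$. It is connected, because the search first enters $v^+$ either from $v^-$ or backward along a flow path. If this set has a blocked vertex, that vertex is the new exit. Otherwise we apply Lemma~\ref{lem:exit} to a spanning tree of it. The flow uses only vertices seen in at most $(k+1)^2$ such searches, so this case takes time $k^{O(1)}\nu$.

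Finally, suppose that the search ends, and let $A$ be the set of reachable vertices. It is connected by the same argument. No vertex of $A\setminus C$ is blocked, so $A$ avoids $N[t]$. For $x\in N(A)$ the search reached $x^-$ but not $x^+$, so $x$ lies on $k+1$ paths. By $(\dagger)$, everything before $x$ on these paths is in $A$. Hence no path contains two vertices of $N(A)$, which gives $(k+1)|N(A)|\le\phi$. The claim about initial segments also follows from $(\dagger)$. The search visited only copies of vertices in $N[A]\setminus C$, and each $v^-$ has at most $k+2$ outgoing residual arcs. This gives the time bound.
\end{proof}

We may omit the sink and let $N[t]$ be empty. Running Lemma~\ref{lem:step} from $C=\{s\}$ until it gets stuck or $\phi=(k+1)(\ell+1)$, and applying \eqref{eq:flow}, gives the following.

\begin{corollary}[Local Cuts]\label{cor:localcut}
Given a vertex $s$ and $0\le\ell\le k$, a deterministic $k^{O(1)}\nu$-time algorithm either finds a set $A\ni s$ with $|N(A)|\le\ell$ and $\vol(A)=O(k^3\nu)$, or correctly reports that no set $A\ni s$ has $|N(A)|\le\ell$ and $\vol(A)\le\nu$.
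\end{corollary}

\subsection{Local Important Separators.}

We follow the standard branching of~\cite{CLL09}, which~\cite{ALLS26} also uses. A call receives a side $C$ of volume at most $\nu$ and a set $F\subseteq N_G(C)$. Its \emph{targets} are the important sides $A^*\supseteq C$ of size at most $k$ and volume at most $\nu$ with $F\subseteq N_G(A^*)$. The first call has $C=\{s\}$ and $F=\emptyset$.

Let $b=k-|F|$. Let $\lambda$ be the minimum of $|N(A)|$ over the small sets $A\supseteq C$, or $\infty$ if there are none. Every target is small and has $|N(A^*)|\le b$.

\begin{claim}\label{cl:absorb}
If $A\supseteq C$ is connected, avoids $F\cup N[t]$, and has $|N(A)|\le\lambda$, then $A$ is contained in every target.
\end{claim}

\begin{proof}
Let $A^*$ be a target, so that $\lambda\le k$. The set $A\cap A^*$ contains $C$ and has volume at most $\nu$, so it has at least $\lambda$ neighbors. By submodularity, $|N(A\cup A^*)|\le|N(A^*)|$. Since $F\subseteq N_G(A^*)$, the same inequality holds in $G$. The union is a side and $A^*$ is important, so $A\subseteq A^*$.
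\end{proof}

\paragraph{The Algorithm.}
Each call starts with the empty flow and the initial set of blocked vertices.
\begin{enumerate}
\item Run Lemma~\ref{lem:step} from $C$. If $\phi$ reaches $(k+1)(b+1)$, return nothing. Otherwise it gets stuck with a set $A$.
\item If $\vol(A)>\nu$, return nothing. Otherwise set $C\gets A$. If $N(C)=\emptyset$, output $C$ and return.
\item Choose $x\in N(C)$. If $x$ is blocked or $\vol(C\cup\{x\})>\nu$, call $(C,F\cup\{x\})$ and return.
\item Continue the same flow from $C\cup\{x\}$. If it gets stuck with a set $A$ before $\phi$ reaches $(k+1)(|N(C)|+1)$, go to Step 2. Otherwise call both $(C\cup\{x\},F)$ and $(C,F\cup\{x\})$.
\end{enumerate}

\paragraph{Correctness.}
If Step 1 returns, then by \eqref{eq:flow} there is no target. Whenever we enter Step 2, we have $|N(A)|\le\min(b,\lambda)$. The first time this follows from \eqref{eq:flow}, and later from the threshold in Step 4.

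By Claim~\ref{cl:absorb}, every target contains $A$. So there is no target if $\vol(A)>\nu$. Otherwise $A$ is small and $|N(A)|=\lambda$, so setting $C\gets A$ changes neither $\lambda$ nor the targets. If $N(C)=\emptyset$, then $C$ is the only possible target, and its separator is $F$.

In Steps 3 and 4, each target has $x$ inside it or in its separator. The first possibility is excluded in Step 3. So every target is passed on to a recursive call.

\paragraph{Running Time.}
A call that recurses has $1\le\lambda\le b$. In the call $(C\cup\{x\},F)$ the value $\lambda$ is larger, by \eqref{eq:flow}. In the call $(C,F\cup\{x\})$ the value $b$ drops by one and $\lambda$ drops by at most one. So $2b-\lambda$ decreases in each call. The recursion has depth at most $2k$ and at most $4^k$ leaves.

Within a call, $\phi$ increases at most $(k+1)^2$ times. Each stuck search but the last is followed by adding $A$ and then $x$ to the source set. That set only grows and its volume stays at most $\nu$, so these searches cost $O(k^2\nu)$ in total. A call therefore takes time $k^{O(1)}\nu$, which proves Theorem~\ref{thm:local}.

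\section{Lean Decompositions of Unbreakable Graphs.}\label{sec:unb}

From now on $k\ge2$. For $k=1$ the connected components give a lean decomposition. The main theorem of this section is the following.

\begin{theorem}\label{thm:unb}
Given $Q\ge k$ and a $(Q,k-1)$-unbreakable graph, we can compute a $k$-lean decomposition in time $k^{O(k)}Q^{O(1)}(n+m)$.
\end{theorem}

\subsection{Overloaded Sets.}

Let $B$ be a set such that every component of $G-B$ has fewer than $k$ neighbors. Call a set $I$ \emph{overloaded} if
\[
|N(I)|<k\qquad\text{and}\qquad|I\cap B|>|N(I)\setminus B|.
\]
Call it \emph{irreducible} if moreover no union of some but not all components of $G[I]$ is overloaded. If $(L,R)$ has order less than $k$ and $|L\cap B|>|L\cap R|$, then $L\setminus R$ is overloaded. Some union $I$ of its components is then irreducible, and $N[I]\subseteq L$.

A \emph{link} of a vertex $v$ is a vertex of $B\setminus\{v\}$ joined to $v$ by a path with no inner vertex in $B$. For $v\in B$, fix a list of $k^2+k$ links of $v$, or of all its links if there are fewer. Let $\cZ(v)$ be the family of sets of size at most $k$ that can be built from $\{v\}$ by repeatedly adding a vertex from the list of a current member. Then $|\cZ(v)|\le k^{O(k)}$.

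The next lemma adapts the connectivity argument for minimal witnesses in~\cite{CKLPPSW21,ALLLS25,ALLS26}.

\begin{lemma}\label{lem:cand}
Let $I$ be irreducible. Then every component of $G[I]$ meets $B$. For every $v\in I\cap B$, some $Z\in\cZ(v)$ satisfies $Z\subseteq N[I]$ and $|Z|=|N(I)|+1$.
\end{lemma}

\begin{proof}
A component that avoids $B$ could be dropped, which proves the first claim. It follows that each vertex of $N(I)\cap B$ is a link of a vertex of $I\cap B$.

Next, $I\cap B$ is connected under links. Otherwise we can split $I$ into two nonempty unions of components $I_1,I_2$ with no link between $I_1\cap B$ and $I_2\cap B$. A common neighbor of $I_1$ and $I_2$ outside $B$ would give such a link. So $N(I_1)\setminus B$ and $N(I_2)\setminus B$ are disjoint, and one of $I_1,I_2$ is overloaded. This is a contradiction.

A vertex $u\in I\cap B$ has fewer than $k^2$ links outside $N[I]$. Indeed, a path to such a link passes through a component of $G-B$ that meets $N(I)$. There are fewer than $k$ such components, each with fewer than $k$ neighbors.

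Now search from $v$, moving from a vertex $u\in I$ to the members of its list that lie in $N[I]$. If we reach some $u\in I$ whose list has length $k^2+k$, then we reach at least $k$ vertices. Otherwise we reach all of $N[I]\cap B$. In both cases we reach more than $|N(I)|$ vertices, and the first $|N(I)|+1$ of them form $Z$.
\end{proof}

\subsection{A Polynomial-Time Algorithm.}

\begin{lemma}\label{lem:poly}
A $k$-lean decomposition of any graph can be computed in time $k^{O(k)}n^{O(1)}$.
\end{lemma}

We start from a single bag and apply the exchange step of Bellenbaum and Diestel~\cite{BD02} while there is a witness. Our potential is a variant of the one in~\cite{CKLPPSW21}, which treats witnesses with $t_1=t_2$. Define
\[
\varphi(a)=\sum_{i=1}^a3^{\min(i,2k+2)},\qquad\Phi=\sum_{t\in V(T)}\varphi(|\beta(t)|).
\]
Initially $\Phi\le9^{k+1}n$. If $a_1,a_2<a$ and $a_1+a_2\le a+2k$, then convexity gives
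\begin{equation}\label{eq:phi}
\varphi(a_1)+\varphi(a_2)\le\varphi(a-1)+\varphi(\min(a-1,2k+1))<\varphi(a).
\end{equation}
The next two claims therefore prove Lemma~\ref{lem:poly}. In both, $(T,\beta)$ is a cleaned decomposition with adhesion less than $k$.

\begin{claim}
In time $k^{O(k)}n^{O(1)}$ we can find a witness whose nodes are at minimum distance in $T$, or conclude that there is no witness.
\end{claim}

\begin{proof}
Suppose that $(L,R)$ is a witness for $t,t$, and take $B=\beta(t)$. Choose irreducible unions of components $I_1\subseteq L\setminus R$ and $I_2\subseteq R\setminus L$, with sets $Z_1,Z_2$ as in Lemma~\ref{lem:cand}. By symmetry assume $|N(I_1)|\le|N(I_2)|$. The separation $(N[I_1],V(G)\setminus I_1)$ has $Z_1$ on its first side and $Z_2$ on its second, and its order is less than both $|Z_1|$ and $|Z_2|$. So we find a witness by computing a minimum separation between every two sets of $\bigcup_{v\in B}\cZ(v)$.

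Now suppose that there is no witness with $t_1=t_2$. Fix $\beta^*(t)\subseteq\beta(t)$ of size $\min(|\beta(t)|,2k)$ for each $t$. If $(L,R)$ is a witness of order $\ell$ for $t_1,t_2$, then $|R\cap\beta(t_1)|\le\ell$, and so $|L\cap\beta^*(t_1)|>\ell$. Likewise $|R\cap\beta^*(t_2)|>\ell$. It thus suffices to try all pairs of subsets of $\beta^*(t_1)$ and $\beta^*(t_2)$, for all pairs of nodes in order of distance.
\end{proof}

\begin{claim}
Given a witness whose nodes $t_1,t_2$ are at minimum distance, we can compute in polynomial time a cleaned decomposition with adhesion less than $k$ and smaller $\Phi$.
\end{claim}

\begin{proof}
Let $\pi$ be the $t_1$--$t_2$ path. The witness gives a number $p\le k$ and $p$-element sets $Z_i\subseteq\beta(t_i)$ such that all adhesions on $\pi$ have size at least $p$, and some separation between $Z_1$ and $Z_2$ has order less than $p$.

Let $T_x$ be the subtree of nodes whose bags contain $x$, and let $d(x)$ be its distance from $\pi$. Among the separations $(X_1,X_2)$ with $Z_i\subseteq X_i$, choose one whose separator $S$ has minimum size and, subject to this, minimum $\sum_{x\in S}d(x)$. This is a weighted minimum cut problem. For $i=1,2$ let
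\[
\beta_i(t)=(\beta(t)\cap X_i)\cup\{x\in S: t\text{ is on the path from }t_{3-i}\text{ to }T_x\}.
\]
Then $(T,\beta_i)$ is a tree decomposition of $G[X_i]$ with $S\subseteq\beta_i(t_{3-i})$. Joining the two at these nodes gives a tree decomposition of $G$, in which the new edge has adhesion $S$.

Fix a node $t$. We compare $\beta_1(t)$ with $\beta(t)$; the case of $\beta_2$ is symmetric. Let $P$ be the set of vertices $x\notin\beta(t)$ such that $t$ is on the path from $t_2$ to $T_x$. Then $N(P)\subseteq\beta(t)$, $Z_2\cap P=\emptyset$, and $\beta_1(t)=(\beta(t)\cap X_1)\cup(S\cap P)$. The separation
\[
(X_1',X_2')=(X_1\cup P\cup\beta(t),\;X_2\setminus P)
\]
has $Z_i\subseteq X_i'$. Its separator is $(S\setminus P)\cup(\beta(t)\setminus X_1)$, of size $|S|+|\beta(t)|-|\beta_1(t)|$. The minimality of $|S|$ gives $|\beta_1(t)|\le|\beta(t)|$. The same argument applies to a node that subdivides an edge and has the adhesion as its bag. So no adhesion grows.

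Suppose that $|\beta_1(t)|=|\beta(t)|$, so that $(X_1',X_2')$ has order $|S|<p$. There are three cases.
\begin{itemize}
\item If $t=t_2$, then $Z_2\subseteq X_1'\cap X_2'$, which is impossible.
\item If $t$ is another node of $\pi$, let $t'$ be the next node toward $t_2$. Then $X_1'$ contains the adhesion of $tt'$, so $(X_1',X_2')$ is a witness for $t',t_2$. This contradicts the minimum distance.
\item If $t\notin\pi$, then every vertex of $S\cap P$ has larger $d$ than every vertex of $\beta(t)\setminus X_1$. These two sets have equal size, so by the choice of $S$ both are empty. Hence $\beta_1(t)=\beta(t)$ and $\beta_2(t)\subseteq S$.
\end{itemize}

Root the new tree at an end of the new edge, and clean it. This removes every non-root bag contained in $S$. So each old bag either survives as at most one unchanged copy, or is replaced by at most two smaller bags whose sizes sum to at most $|\beta(t)|+2|S|$. The second case holds for all nodes of $\pi$. By \eqref{eq:phi}, $\Phi$ decreases.
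\end{proof}

\subsection{Proof of Theorem~\ref{thm:unb}.}

Let $c$ be a large constant. If $n\le ck^3Q^2$, we use Lemma~\ref{lem:poly}. Otherwise each separation of order less than $k$ has exactly one side with at most $Q$ vertices, which we call its \emph{minor} side. We first compute a central bag, by a queue-driven elimination as in~\cite{ALLS26}.

\begin{lemma}\label{lem:center}
In time $k^{O(k)}Q^{O(1)}n$ we can find a set $B$ such that
\begin{enumerate}
\item each component of $G-B$ has at most $Q$ vertices and fewer than $k$ neighbors, and
\item each separation $(L,R)$ of order less than $k$ with minor side $L$ has $|L\cap B|\le|L\cap R|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with $B=V(G)$ and keep property 1 throughout. Then every vertex outside $B$ has degree at most $2Q$, and the links of any vertex of degree at most $2Q$ can be listed on demand in time $Q^{O(1)}$. Call an irreducible set $I$ \emph{bad} if $|N[I]|\le Q$. Property 2 holds once there is no bad set. A vertex of degree more than $Q$ lies in no bad set, so we give it an empty list. Lemma~\ref{lem:cand} still holds for bad sets.

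\paragraph{The Algorithm.}
We keep a queue, initially containing all vertices. While it is nonempty, we remove a vertex $v$ and skip it if $v\notin B$. Otherwise, for each $Z\in\cZ(v)$, we temporarily add a vertex $s$ adjacent to $Z$ and apply Corollary~\ref{cor:localcut} with $\ell=|Z|-1$ and $\nu=2Q^2$. If all these calls fail, we go to the next vertex of the queue.

Suppose that a call returns $A$. Then $(L,R)=(N[A]\setminus\{s\},V(G)\setminus A)$ is a separation of $G$ with $|L\cap R|<|Z|\le|L\cap B|$. Since $|L|=O(k^3Q^2)$, we have $|R|>Q$, and therefore $|L|\le Q$.

Compute a minimum-order separation $(L^*,R')$ of $G[L]$ with $L\cap B\subseteq L^*$ and $L\cap R\subseteq R'$. Edges inside $L\cap R$ are irrelevant here, so this takes time $Q^{O(1)}$. Then $(L^*,R'\cup R)$ is a separation of $G$ with separator $S=L^*\cap R'$, and $|S|\le|L\cap R|$. By Menger's theorem, $G[L^*]$ has disjoint paths from all vertices of $S$ to $B$. We update
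\[
B\gets(B\setminus L^*)\cup S,
\]
which decreases $|B|$. We then add to the queue the vertex $v$, each vertex $x$ that entered or left $B$, and all links of each such $x$ with respect to the new $B$.

\paragraph{Correctness.}
Consider a component $D'$ of $G-B$ after an update. If $D'\subseteq L^*$, then $|D'|\le Q$ and $N(D')\subseteq S$. Otherwise $D'$ lies in an old component $D$, and
\[
N(D')\subseteq(N(D)\setminus L^*)\cup(S\cap N[D]).
\]
The disjoint paths that start in $S\cap N[D]$ meet $N(D)\cap L^*$ in distinct vertices. So $|N(D')|\le|N(D)|$, and property 1 is kept.

We claim that for every bad set $I$, the queue always contains a vertex of $I\cap B$. This is true initially. If $v\in I\cap B$ is removed, take $Z$ from Lemma~\ref{lem:cand}. The set $I\cup\{s\}$ has volume at most $2Q^2$ and fewer than $|Z|$ neighbors, so the calls for $v$ cannot all fail.

Now let $I$ be bad after an update. If $N[I]\cap B$ did not change, then $I$ was bad before, and its vertex is still in the queue. Otherwise some $x\in N[I]$ entered or left $B$. Then $x$ lies in or next to a component of $G[I]$, and this component meets $B$. So $x$ or one of its links lies in $I\cap B$ and was added to the queue. Hence no bad set remains at the end.

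\paragraph{Running Time.}
There are at most $n$ updates. A vertex that enters or leaves $B$ has degree at most $2Q$, so each update adds $Q^{O(1)}$ vertices to the queue. Each vertex of the queue is processed in time $k^{O(k)}Q^{O(1)}$.
\end{proof}

For each component $D$ of $G-B$, let $H_D$ be $G[N[D]]$ with $N(D)$ made into a clique. It has at most $2Q$ vertices. We compute a $k$-lean decomposition of $H_D$ by Lemma~\ref{lem:poly}, choose a node $t_D$ whose bag contains $N(D)$, and join $t_D$ to a central node with bag $B$. This takes time $k^{O(k)}Q^{O(1)}n$, and all adhesions have size less than $k$.

Suppose that $(L,R)$ is a witness of order $\ell$ for $t_1,t_2$. By symmetry let $L$ be the minor side. By property 2, $t_1$ is not the central node, so it belongs to the decomposition of some $H_D$. Let $S=N(D)$.

The separation $(L\cup N[D],R\setminus D)$ has order $|(L\cap R)\setminus D|+|S\setminus L|$. Its first side has at most $3Q$ vertices and contains $S\subseteq B$. If the order were less than $|S|$, this side would be minor and would violate property 2. Hence $|(L\cap R)\setminus D|\ge|L\cap S|$. It follows that
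\[
\bigl(L\cap N[D],\;(R\cap N[D])\cup S\bigr)
\]
is a separation of $H_D$ of order $|L\cap R\cap D|+|L\cap S|\le\ell$.

If $t_2$ belongs to the decomposition of $H_D$, this separation is a witness there for $t_1,t_2$. Otherwise $S$ is an adhesion on the $t_1$--$t_2$ path, so $|S|>\ell$ and it is a witness for $t_1,t_D$. Both cases contradict the leanness of that decomposition. This proves Theorem~\ref{thm:unb}.

\section{Confining the Separators.}\label{sec:confine}

In this section $m\le kn$, $h=5k$ and $\epsilon=1/(100k^4)$. A tree decomposition is \emph{coarse} if it has $O(n)$ nodes, its adhesions have size at most $h$, and its bags are $(h,k-1)$-unbreakable in $G$.

\subsection{A Coarse Decomposition.}

The next lemma is essentially Korhonen's generalization~\cite{Kor25} of Bodlaender's technique~\cite{Bod96}. We include a proof for completeness.

\begin{lemma}\label{lem:coarse}
In time $k^{O(1)}n$ we can compute a graph $G_1$ with at most $(1-\epsilon)n$ vertices and at most $m$ edges. Given a cleaned $k$-lean decomposition of $G_1$, we can compute a coarse decomposition of $G$ in time $k^{O(1)}n$.
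\end{lemma}

\begin{proof}
Compute a maximal matching $M$. If $|M|\ge\epsilon n$, let $G_1$ be obtained by contracting $M$. Undoing the contractions in all bags at most doubles each adhesion. The image in $G_1$ of a separation of $G$ is a separation of no larger order. So if the order is less than $k$, then each expanded bag has fewer than $2k$ vertices on one of the sides.

Now let $|M|<\epsilon n$, and let $U$ be the set of matched vertices. The other vertices form an independent set, so at most $n/4$ of them have degree more than $4k$. Let $I_0$ be the set of unmatched vertices of degree at most $4k$.

Let $J$ be the graph on $U$ in which two vertices are adjacent if they have a common neighbor in $I_0$. Apply Theorem~\ref{thm:NI} to $J$ with parameter $8k^3$, obtaining $J'$. For each edge of $J'$, mark $k$ common neighbors of its ends in $I_0$, or all of them if there are fewer. This marks at most $8k^4|U|\le0.16n$ vertices. So the set $I$ of unmarked vertices of $I_0$ has size at least $n/2$. Let $G_1=G-I$.

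Take $v\in I$ and distinct $a,b\in N(v)$. We claim that no set $S$ of fewer than $k$ other vertices separates $a$ from $b$ in $G_1$. If $ab\in E(J')$, then $a$ and $b$ have $k$ marked common neighbors, since $v$ was left unmarked. Otherwise $J'$ has $8k^3$ internally disjoint $a$--$b$ paths. Replace each of their edges by a path through a marked vertex. Any vertex of $S$ lies on fewer than $8k^2$ of the resulting walks, so one walk avoids $S$.

Thus the vertices of $N(v)$ pairwise share a bag of the lean decomposition, and some bag contains $N(v)$. We attach to it a leaf with bag $N[v]$. The new bags have at most $h$ vertices. The old bags remain unbreakable, since each separation of $G$ restricts to one of $G_1$.
\end{proof}

\subsection{The Confining Set.}

Call a set $W$ \emph{$\Delta$-confining} if every separation of order less than $k$ can be turned, by changing the position of at most $\Delta$ vertices, into a separation of no larger order whose separator lies in $W$.

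\begin{lemma}\label{lem:confine}
Given a coarse decomposition $(T,\beta)$ and an integer $1\le g\le n$, we can compute in time $k^{O(k)}n$ a $\Delta$-confining set $W$ with $|W|\le k^{O(k)}n/g$, where $kg\le\Delta\le2^{O(k)}g$.
\end{lemma}

\paragraph{Patches.}
A \emph{patch} is a set $P$ with $|P|\le kg$ and $|N(P)|\le2h$. As in mimicking networks~\cite{HKNR98}, we store one best separation for each behavior on $N(P)$. Precisely, consider the graph on $N[P]$ formed by the edges that meet $P$. For each of the at most $3^{2h}$ ways to place the vertices of $N(P)$ in $L\setminus R$, $L\cap R$ and $R\setminus L$, we store a consistent separation of this graph of minimum order, if that order is less than $k$. Let $M(P)$ be the union of the stored separators, so $|M(P)|\le2^{O(k)}$.

To \emph{repair} a separation of $G$ of order less than $k$ at $P$, we replace it on $P$ by the stored separation that agrees with it on $N(P)$. The order does not increase, and the separator now meets $P$ only within $M(P)$.

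\paragraph{Cutting the Tree.}
Process $T$ from the leaves up. Mark a node when its bag and the bags of the descendants joined to it through unmarked nodes have total size more than $g$. Then mark the root, and close the marked set under lowest common ancestors. The total bag size is $O(kn)$, so $O(kn/g)$ nodes are marked.

Each component of unmarked nodes has total bag size at most $g$ and is adjacent to one or two marked nodes. We call it a \emph{pendant} in the first case and a \emph{bridge} in the second. There are fewer bridges than marked nodes. Let $V_0$ be the union of the marked bags. For a bridge, the vertices of its bags outside $V_0$ form a patch.

Fix a marked node $t$, and consider the components of $G-V_0$ that lie in pendants at $t$. Each has at most $g$ vertices and at most $h$ neighbors, all in $\beta(t)$. A \emph{group} at $t$ is the union of all such components with a given neighborhood. It is \emph{heavy} if it has more than $kg$ vertices, and \emph{light} otherwise. A light group is a patch. A heavy group has more than $k$ components, and there are at most $n/g$ heavy groups in total. We define two sets.
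\begin{itemize}
\item $U_t$ is the union of the adhesions at $t$ that do not lead to pendants, and of the neighborhoods of the heavy groups at $t$.
\item $V_t$ is the union of $\beta(t)$ and the light groups at $t$.
\end{itemize}
Then $\sum_t|U_t|=O(k^2n/g)$, and all neighbors of $V_t\setminus U_t$ lie in $V_t$. The vertices outside $\bigcup_tU_t$ are partitioned into \emph{cells} of three kinds: the patches of bridges, the heavy groups, and the sets $V_t\setminus U_t$.

\paragraph{The Set $W$.}
Let $H_t$ be $G[\beta(t)]$ with the neighborhood of each light group at $t$ made into a clique. Call a vertex \emph{low} if its degree in $H_t$ is at most $kh$. Let $J_t$ be the set of vertices that can be reached from $U_t$ by a path of $H_t$ that has length at most $h$ and consists of low vertices. The set $W$ is the union of
\begin{itemize}
\item $U_t\cup N_{H_t}[J_t]$, for all marked $t$;
\item $M(P)$, for the patches $P$ of all bridges;
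\item $M(\Gamma)$, for all marked $t$ and all light groups $\Gamma$ at $t$ with a neighbor in $J_t$.
\end{itemize}
We have $|J_t|\le(kh+1)^h|U_t|$. The light groups at $t$ next to a low vertex $v$ have distinct neighborhoods, which are subsets of $N_{H_t}[v]$ of size at most $h$. So there are $k^{O(k)}$ of them, and $|W|\le k^{O(k)}n/g$. The patches are disjoint, and each needs $2^{O(k)}$ flow computations of value at most $k$. Hence the construction takes time $k^{O(k)}n$.

\begin{proof}[Proof of Lemma~\ref{lem:confine}]
It remains to show that $W$ is confining. Let $(L,R)$ have order less than $k$. Its separator meets fewer than $k$ cells, and we treat these one at a time. Each treatment changes $2^{O(k)}g$ vertices, all within the cell, and does not increase the order. Afterwards the separator meets the cell only within $W$.

\medskip\noindent\textbf{Case 1: the patch of a bridge.} We repair the separation there.

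\medskip\noindent\textbf{Case 2: a heavy group $\Gamma$.} One of its components avoids the separator, and by symmetry lies in $L\setminus R$. Then $N(\Gamma)\subseteq L$. We move every component of $\Gamma$ that meets the separator into $L\setminus R$. This changes at most $kg$ vertices.

\medskip\noindent\textbf{Case 3: a set $V_t\setminus U_t$.} By unbreakability and symmetry, assume $|L\cap\beta(t)|\le h$. A light group at $t$ that meets $L$ either meets the separator, or has a component in $L\setminus R$ and hence has its neighborhood in $L\cap\beta(t)$. Therefore
\[
|L\cap V_t|\le h+(k+2^h)kg.
\]

Every $v\in(L\setminus R)\cap\beta(t)$ is low. Indeed, it has at most $h$ neighbors of $H_t$ in $L$. Any other neighbor comes from a group that meets the separator, and there are at most $k-1$ such groups, each with at most $h$ neighbors.

Let $I$ be the union of the components of $G[V_t\cap(L\setminus R)]$ that meet $U_t$. Move all vertices of $V_t\setminus(U_t\cup N[I])$ into $R\setminus L$. This changes only vertices of $L\cap V_t$. The result is a separation: the moved vertices have all their neighbors in $V_t$, and the only vertices of $V_t$ left in $L\setminus R$ are those of $I$.

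The set $I\cap\beta(t)$ consists of at most $h$ low vertices, each joined to $U_t$ by a path of $H_t$ within this set. So $I\cap\beta(t)\subseteq J_t$. Also, any light group that meets $N[I]$ has a neighbor in $I\cap\beta(t)$, because each vertex of $I$ is joined to $U_t$ within $I$.

Every separator vertex left in the cell lies in $N(I)$. If it is in $\beta(t)$, it is therefore in $N_{H_t}[J_t]\subseteq W$. If it is in a light group $\Gamma$, then $M(\Gamma)\subseteq W$, and we repair the separation at $\Gamma$. These repairs change at most $k^2g$ further vertices.
\end{proof}

\section{The Lean Decomposition Algorithm.}\label{sec:main}

\subsection{Doubly Well-Linked Separations.}

The following notion and its use for gluing are due to Korhonen~\cite{Kor25}, who builds on~\cite{RS91}. We use a version for vertex separations.

\begin{definition}
A separation $(X,Y)$ with separator $S$ is \emph{doubly well-linked} if for every separation $(L,R)$, both $|L\cap R\cap X|$ and $|L\cap R\cap Y|$ are at least $\min(|L\cap S|,|R\cap S|)$. A tree decomposition is doubly well-linked if the separations of all its edges are.
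\end{definition}

For any two separations, $(L\cap X,R\cup Y)$ is a separation, and its order is
\begin{equation}\label{eq:corner}
|L\cap R\cap X|+|S\setminus R|=|L\cap R|-|L\cap R\cap Y|+|L\cap S|.
\end{equation}
So if $(X,Y)$ is doubly well-linked and $|L\cap S|\le|R\cap S|$, then $(L\cap X,R\cup Y)$ has order at most $|L\cap R|$. The same holds with $L$ and $R$ exchanged, or with $X$ and $Y$ exchanged.

\begin{lemma}[Uncrossing]\label{lem:uncross}
Let $t$ be a node of a doubly well-linked decomposition, and let $(L,R)$ be a separation of $G$. The torso of $t$ has a separation $(L',R')$ of no larger order with $L'\supseteq L\cap\beta(t)$ and $R'\supseteq R\cap\beta(t)$. Each vertex of $L'\cap R'$ lies in $L\cap R$ or in an adhesion.
\end{lemma}

\begin{proof}
Take the edges at $t$ in turn. Let $(X,Y)$ be the separation of the edge, with $\beta(t)\subseteq X$. Replace $(L,R)$ by $(L\cap X,R\cup Y)$ or by $(L\cup Y,R\cap X)$, whichever has smaller order. The order does not increase. Within $\beta(t)$, the only change is that the adhesion is added to one side. At the end each adhesion lies in a side, so the restriction to $\beta(t)$ is a separation of the torso.
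\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
Let $(T,\beta)$ be doubly well-linked with adhesion less than $k$. Take a $k$-lean decomposition of each torso. For each edge of $T$, join the decompositions of its two ends by an edge between bags that contain its adhesion. The result is a $k$-lean decomposition of $G$.
\end{lemma}

\begin{proof}
The result is a tree decomposition with adhesion less than $k$. Suppose that $(L,R)$ is a witness for $u_1,u_2$, and choose it so that the $u_1$--$u_2$ path has as few joining edges as possible. If it has none, Lemma~\ref{lem:uncross} gives a witness in the decomposition of one torso, a contradiction.

Otherwise let $uu'$ be the first joining edge on the path. Let $(X,Y)$ be its separation, with $X$ on the side of $u_1$. Its adhesion $S$ has more than $|L\cap R|$ vertices. If $|L\cap S|\le|R\cap S|$, then $(L\cap X,R\cup Y)$ is a witness for $u_1,u$. Otherwise $(L\cup X,R\cap Y)$ is a witness for $u',u_2$. In both cases the path has fewer joining edges, a contradiction.
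\end{proof}

The next lemma is the reason that we never need to test well-linkedness.

\begin{lemma}\label{lem:balanced}
Let $U$ be $(q,j-1)$-unbreakable. Every separation $(X,Y)$ of order at most $j$ with $|X\cap U|>2q$ and $|Y\cap U|>2q$ is doubly well-linked.
\end{lemma}

\begin{proof}
Suppose that $|L\cap R\cap X|<\min(|L\cap S|,|R\cap S|)$. By \eqref{eq:corner}, the separation $(L\cap X,R\cup Y)$ has order less than $|S|\le j$. Its second side has more than $q$ vertices of $U$, so $|L\cap X\cap U|\le q$. In the same way $|R\cap X\cap U|\le q$. Hence $|X\cap U|\le2q$, a contradiction. The argument for $Y$ is symmetric.
\end{proof}

\subsection{Splitting by Increasing Order.}

\begin{lemma}\label{lem:rounds}
Let $m\le kn$, and let $W$ be $\Delta$-confining with $\Delta\ge k$. We can compute a doubly well-linked decomposition with $O(kn)$ nodes, adhesion less than $k$, and $((8k)^k\Delta,k-1)$-unbreakable bags. This takes time $k^{O(1)}n$, plus calls for cleaned $k'$-lean decompositions with $k'\le k$. The graphs in these calls have at most $k(|W|+kn/\Delta)$ vertices and $k^{O(1)}n$ edges in total.
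\end{lemma}

\begin{proof}
Let $q_j=(8k)^{j+1}\Delta$. We start from a single bag and perform rounds $j=0,\dots,k-1$. After round $j$ the following will hold.
\begin{enumerate}
\item The decomposition is doubly well-linked.
\item Each adhesion is a subset of $W$ of size at most $j$.
\item Each bag is $(q_j,j)$-unbreakable in $G$.
\end{enumerate}
For $j=-1$ these statements are vacuous.

\paragraph{The Algorithm.}
In round $j$, write $q=q_{j-1}$. Bags with at most $4q$ vertices are left alone. Let $U$ be a larger bag and let $H$ be its torso. The graph $H$ is $(q,j-1)$-unbreakable, since its separations extend to $G$.

Let $H^W$ be $H[U\cap W]$ with the neighborhood of each component $D$ of $H-W$ made into a clique. We obtain a $(j+1)$-lean decomposition of $H^W$ by one call. In that call, each clique $N(D)$ with more than $k$ vertices is represented by joining $k$ of its vertices to all the others. This does not change the separations of order less than $k$.

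We extend the result to a decomposition of $H$. For each component $D$, choose a bag containing $N(D)$. If $|N(D)|>j$, add $D$ to that bag. Otherwise attach a new leaf with bag $N[D]$. Then apply chaining, and call the outcome $(T',\beta')$. Its adhesions are subsets of $W$ of size at most $j$.

Call an edge of $T'$ \emph{balanced} if both sides of its separation of $H$ have more than $2q$ vertices. Contract all unbalanced edges, taking unions of bags. Replace the node of $U$ by the resulting tree, and attach each old neighbor to a bag that contains its adhesion.

\paragraph{Correctness.}
Property 2 is clear. The old edges keep their separations, and Lemma~\ref{lem:balanced} applies to the new ones. This gives property 1.

For property 3, fix a new bag $U'$. Since $|U|>4q$, each unbalanced edge has exactly one \emph{light} side, with at most $2q$ vertices. Direct the edge away from that side. No node has two outgoing edges, because their light sides would cover $U$. So the subtree contracted to $U'$ has a node $u$ to which all its edges point. Hence $U'$ is contained in the union of $\beta'(u)$ and the light sides of the edges entering $u$.

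Consider a separation of $G$ of order at most $j$. By changing at most $\Delta$ vertices we move its separator into $W$. We then apply Lemma~\ref{lem:uncross} in the decomposition from the previous round. This gives a separation $(L,R)$ of $H$ of order at most $j$, with $L\cap R\subseteq W$, and no vertex of $U$ leaves a side in this second step. It suffices to show that
\begin{equation}\label{eq:goal}
\min(|L\cap U'|,|R\cap U'|)\le j+(3j+6)q,
\end{equation}
because $j+(3j+6)q+\Delta\le(3j+8)q\le8kq$.

First we show that one side contains at most $j$ vertices of $\beta'(u)$. Each component $D$ of $H-W$ avoids the separator, so it lies in one side together with $N(D)$. In particular $(L,R)$ restricts to a separation of $H^W$. If $\beta'(u)$ is a leaf bag $N[D]$, take the side that avoids $D$. Otherwise, leanness gives a side with at most $j$ vertices of $\beta'(u)\cap W$. That side contains no component added to $\beta'(u)$, since these have more than $j$ neighbors in the bag.

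So assume that $S=L\cap\beta'(u)$ has at most $j$ vertices. We may also assume $|R|>q$, since otherwise \eqref{eq:goal} holds. Every other vertex of $L\cap U'$ lies in a component $C$ of $H-\beta'(u)$ within a light side. If $C$ avoids the separator, then $C\subseteq L\setminus R$ and $N(C)\subseteq S$. We count three kinds of components.
\begin{itemize}
\item At most $j$ components meet the separator. They have at most $2jq$ vertices in total.
\item If $C\subseteq L\setminus R$ and $|N(C)|=j$, then $S$ is the adhesion of the edge at $u$ that leads to $C$. After chaining there are at most three such edges. These components have at most $6q$ vertices in total.
\item If $C\subseteq L\setminus R$ and $|N(C)|<j$, then $N(C)$ lies in one of at most $j$ fixed subsets $S'\subseteq S$ of size less than $j$. Let $C'$ be the union of these components for one $S'$. The separation $(C'\cup S',U\setminus C')$ of $H$ has order less than $j$, and its second side contains $R$. So $|C'|\le q$. These components have at most $jq$ vertices in total.
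\end{itemize}
Adding these bounds to $|S|\le j$ gives \eqref{eq:goal}.

\paragraph{Running Time.}
Root the decomposition at the start of a round. The parts of the bags outside their parent adhesions are disjoint. So at most $n/\Delta$ bags have more than $4q$ vertices. These bags have total size at most $2n$, and they contain at most $|W|+kn/\Delta$ vertices of $W$, counted with multiplicity. A round therefore adds $O(n)$ nodes. All torsos, and all graphs in the calls, have total size $k^{O(1)}n$. Apart from the calls, every step takes time $k^{O(1)}$ times this size.
\end{proof}

\subsection{Putting the Pieces Together.}

\begin{proof}[Proof of Theorem~\ref{thm:lean}]
Let $\epsilon=1/(100k^4)$. Choose $g=k^{O(k)}$ so large that the output of Lemma~\ref{lem:confine} satisfies
\[
k(|W|+kn/\Delta)\le\epsilon n/2.
\]
This is possible because $|W|\le k^{O(k)}n/g$, with a constant independent of $g$, and $\Delta\ge g$. The algorithm is as follows.
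\begin{enumerate}
\item Apply Theorem~\ref{thm:NI}, so that $m\le kn$. If $n<g$, return the decomposition of Lemma~\ref{lem:poly}.
\item Compute the graph $G_1$ of Lemma~\ref{lem:coarse}. Recursively compute a $k$-lean decomposition of $G_1$, and turn it into a coarse decomposition of $G$.
\item Compute a $\Delta$-confining set $W$ by Lemma~\ref{lem:confine}.
\item Apply Lemma~\ref{lem:rounds}, answering its calls recursively. Let $Q=(8k)^k\Delta=k^{O(k)}$.
\item Apply Theorem~\ref{thm:unb} to each torso. Glue the results by Lemma~\ref{lem:glue}, clean the decomposition, and return it.
\end{enumerate}

\paragraph{Correctness.}
The bags from Step 4 are $(Q,k-1)$-unbreakable in $G$, and separations of torsos extend to $G$. So each torso is a $(Q,k-1)$-unbreakable graph, as Theorem~\ref{thm:unb} requires. By Lemma~\ref{lem:glue}, the output is $k$-lean.

\paragraph{Running Time.}
Charge the sparsification at the start of each recursive call to its caller. The graphs in these calls, and the torsos in Step 5, have total size $k^{O(1)}n$. The calls return cleaned decompositions. So the work outside the recursive calls is at most $a_kn$, where $a_k=k^{O(k)}$ may be taken nondecreasing in $k$. This includes the base case, where $n<k^{O(k)}$.

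The recursive calls have parameter at most $k$, and they involve at most
\[
(1-\epsilon)n+\epsilon n/2=(1-\epsilon/2)n
\]
vertices in total. By induction on $n$, the total time is at most $(2a_k/\epsilon)n=k^{O(k)}n$. The first sparsification adds $O(n+m)$.
\end{proof}

\end{document}
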